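\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\esslim}{\operatornamewithlimits{ess\,lim}}
\newcommand{\esssup}{\operatornamewithlimits{ess\,sup}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Int}{\operatorname{Int}}

\title{On uniqueness of entropy solutions of degenerate anisotropic parabolic equations with continuous flux and integrable data}
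\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the largest and the smallest entropy solutions of a degenerate anisotropic parabolic equation coincide whenever the bounded initial function is integrable up to an additive constant. The flux is only continuous, the diffusion matrix is only bounded and measurable, and the dimension is arbitrary. For conservation laws this settles the uniqueness problem in $L^1\cap L^\infty$ left open by Andreianov, B\'enilan and Kruzhkov. As a consequence, Panov's comparison principle holds when one of the initial functions is either periodic or integrable. We also show that $L^1$ cannot be replaced by $L^p$ with any $p>1$.

\medskip
Keywords: degenerate parabolic equations, conservation laws, continuous flux, entropy solutions, uniqueness, comparison principle, Minkowski addition
\end{abstract}

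\section{Introduction}

We study the Cauchy problem
\begin{gather}
u_t+\div_x(\varphi(u)-a(u)\nabla_xu)=0,\quad (t,x)\in\Pi=(0,+\infty)\times\R^n,\label{1}\\
u(0,x)=u_0(x)\in L^\infty(\R^n).\label{2}
\end{gather}
Here $\varphi\in C(\R,\R^n)$ and $a(u)=b^\top(u)b(u)$, where the $n\times n$ matrix $b(u)$ has entries in $L^\infty(\R)$. The choice $a\equiv0$ gives the conservation law
\begin{equation}\label{con}
u_t+\div_x\varphi(u)=0.
\end{equation}
Let $A$ be a primitive of $a$, and let $B_j$ be a primitive of the $j$-th row of $b$. We write $D_x^2\cdot A=\sum_{i,j}\partial_{x_i}\partial_{x_j}A_{ij}$ and, for $g\in C^1$ and continuous $f$,
$$T_g(f)(u)=g(u)f(u)-\int_0^uf(s)g'(s)ds.$$
Solutions are understood in the sense of Chen and Perthame \cite{ChPer}, as in \cite{Pa}.

\begin{definition}\label{def1}
An entropy solution (e.s.) of (\ref{1}), (\ref{2}) is a function $u\in L^\infty(\Pi)$ such that

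(i) $\div_xB_j(u)\in L^2_{loc}(\Pi)$ for $j=1,\ldots,n$;

(ii) $\div_xT_g(B_j)(u)=g(u)\div_xB_j(u)$ for all $j$ and all $g\in C^1(\R)$;

(iii) for all convex $\eta\in C^2(\R)$, in $\D'(\Pi)$,
$$\eta(u)_t+\div_xT_{\eta'}(\varphi)(u)-D_x^2\cdot T_{\eta'}(A)(u)+\eta''(u)\sum_j(\div_xB_j(u))^2\le0;$$

(iv) $\esslim_{t\to0}u(t,\cdot)=u_0$ in $L^1_{loc}(\R^n)$.
\end{definition}

For (\ref{con}) this is Kruzhkov's definition \cite{Kr}. A flux that is not Lipschitz produces infinite speed of propagation, and for $n\ge2$ an e.s. need not be unique \cite{KrPa1,KrPa2}. Uniqueness is known under restrictions on the moduli of continuity of $\varphi$; see \cite{Be,KrPa1,KrPa2,BK} for conservation laws, and \cite{MaT,AndMal,OMZ} for related results on parabolic equations.

Whether such restrictions are needed for $u_0\in L^1\cap L^\infty$ was studied, for equation (\ref{con}), by Andreianov, B\'enilan and Kruzhkov \cite{ABK}. They constructed the largest and the smallest e.s., proved uniqueness when $n-1$ components of the flux are monotone, and left the general case open. As far as we know, it has remained open.

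For equation (\ref{1}) and arbitrary bounded data, Panov \cite{Pa} proved that the largest e.s. $u_+$ and the smallest e.s. $u_-$ exist. He showed that they coincide for periodic data, and deduced the comparison principle when one of the two initial functions is periodic. Our results are the following three theorems.

\begin{theorem}\label{th1}
If $u_0-c\in L^1(\R^n)$ for some $c\in\R$, then $u_-=u_+$. In other words, the e.s. of (\ref{1}), (\ref{2}) is unique.
\end{theorem}

\begin{theorem}\label{th2}
Let $u,v$ be e.s. of (\ref{1}) with initial data $u_0,v_0\in L^\infty(\R^n)$. Suppose that at least one of $u_0,v_0$ is periodic or is the sum of a constant and an integrable function. Then for a.e. $t>0$
$$\int_{\R^n}(u(t,x)-v(t,x))^+dx\le\int_{\R^n}(u_0(x)-v_0(x))^+dx.$$
In particular, $u_0\le v_0$ implies $u\le v$.
\end{theorem}

The decay theorem of \cite{Pa} covers all data vanishing at infinity, and one may ask whether uniqueness extends to that class. It does not, and the exponent $1$ in Theorem~\ref{th1} is exact.

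\begin{theorem}\label{th3}
For every $n\ge2$ and $p>1$ there are a continuous flux $\varphi$ and a function $u_0\in L^p(\R^n)\cap L^\infty(\R^n)$, with $u_0(x)\to0$ as $|x|\to\infty$, such that problem (\ref{con}), (\ref{2}) has more than one e.s.
\end{theorem}

Continuity of the flux cannot be dropped either. For a flux with a jump, an example of non-uniqueness with integrable data is given in \cite{PaDisc}.

Let us describe the proof of Theorem~\ref{th1}. An integrable solution may lose mass at infinity in finite time. We show that $u_+$ loses at least as much mass as $u_-$, which forces $u_+=u_-$. To this end we work in space-time and add to each level set of a subsolution a multiple of the convex hull of the corresponding level set of $u_+$. The result is again a subsolution. This allows us to compare the fluxes at infinity of functions with star-shaped level sets. The general case is reduced to the star-shaped one by an inclusion-exclusion identity.

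Level-wise Minkowski addition comes from convex geometry \cite{MR}. Its use to produce subsolutions is known in the theory of viscosity solutions \cite{ALL,ILS}. We also use Dafermos' polygonal approximation \cite{Da} and Kuznetsov's form of the doubling argument \cite{Ku}.

\section{Preliminaries}

We assume throughout that $\varphi(0)=0$ and $A(0)=0$. The following facts are taken from \cite{Pa} (Theorems 1.1 and 1.2, Proposition 2.2, Corollary 2.1, and the proof of Theorem 1.1).

\smallskip
(P1) The e.s. $u_\pm$ exist. If $v_\pm$ correspond to the data $v_0$, then $\int(u_\pm-v_\pm)^+dx\le\int(u_0-v_0)^+dx$ for a.e. $t$.

(P2) Every e.s. satisfies $\int(\pm(u-k))^+dx\le\int(\pm(u_0-k))^+dx$ for $k\in\R$ and a.e. $t$.

(P3) The limit of a bounded monotone sequence of e.s. is an e.s. with the limit initial data.

\smallskip
Let $u_+^\eps$ be the largest e.s. with data $u_0+\eps$, and let $u_-^\eps$ be the smallest e.s. with data $u_0-\eps$. By (P1) and (P3),
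\begin{equation}\label{eps}
u_+^\eps\downarrow u_+,\qquad u_-^\eps\uparrow u_-\qquad\mbox{as }\eps\downarrow0.
\end{equation}

\subsection{The flux at infinity}

Put $d=n+1$, $X=(t,x)\in\R^d$ and $\Phi(u)=(u,\varphi(u))$. Until the end of Section~\ref{secF}, the functions we compare are defined on $\R^d$ and take values in a fixed segment $[0,M]$. We write $\vee,\wedge$ for maximum and minimum, $\B_r$ for the open ball $|X|<r$, and
$$E_l(f)=\{f>l\},\qquad q(f,g)=\Phi(f\vee g)-\Phi(g).$$
The sets $E_l(f)$, $0<l<M$, are the \emph{level sets} of $f$. We fix a smooth radially nonincreasing cutoff $\zeta$, equal to $1$ on $\B_1$ and to $0$ outside $\B_2$, and put $\zeta_r(X)=\zeta(X/r)$. By $\chi_\rho$ we denote a standard mollifier supported in the ball of radius $\rho$.

For a Radon measure $\sigma\ge0$ on an open set, consider the conditions
\begin{align}
\div\Phi(f\vee k)&\le\sigma\quad\forall k\in[0,M],\label{sub}\\
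\div\Phi(f\wedge k)&\ge-\sigma\quad\forall k\in[0,M].\label{sup}
\end{align}
With $\sigma=0$ they define \emph{subsolutions} and \emph{supersolutions}, respectively. Kruzhkov's doubling of variables gives three standard facts. If $f,g$ satisfy (\ref{sub}) with measures $\sigma_f,\sigma_g$, then $f\vee g$ satisfies it with $\sigma_f+\sigma_g$. The same holds for (\ref{sup}) and $f\wedge g$. Finally, $\div q(f,g)\le0$ for a subsolution $f$ and a supersolution $g$. Subsolutions are also preserved by translations, dilations and $L^1_{loc}$-limits, and hence by countable suprema.

We say that $f$ \emph{decays} if it vanishes for large $|t|$ and its level sets are bounded. Let $\cQ$ be the class of decaying functions that satisfy (\ref{sub}) outside some compact set with a finite measure $\sigma$. Put
$$F_r(f)=-\int\Phi(f)\cdot\nabla\zeta_r\,dX.$$

\begin{lemma}\label{lemF}
Let $f,g\in\cQ$.

(i) The limit $F(f)=\lim_{r\to\infty}F_r(f)$ exists and is nonnegative.

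(ii) $f\vee g,\ f\wedge g\in\cQ$, and $F(f\vee g)+F(f\wedge g)=F(f)+F(g)$.

(iii) If $f_j\in\cQ$ are subsolutions outside a common compact set and $f_j\to f$ in $L^1_{loc}$, then $\limsup F(f_j)\le F(f)$.

(iv) There are numbers $\eps_k(f)$, tending to $0$ as $k\to0$, such that for every compactly supported Lipschitz $\psi\ge0$
\begin{align}
\int\Phi(f\wedge l)\cdot\nabla\psi\,dX&\le\eps_k(f)(1+\|\psi\|_{W^{1,\infty}})&&\mbox{if }0\le l\le k,\label{tail1}\\
\Bigl|F(f)+\int\Phi(f)\cdot\nabla\psi\,dX\Bigr|&\le\eps_k(f)(1+\|\psi\|_{W^{1,\infty}})&&\mbox{if }\psi=1\mbox{ on }E_k(f).\label{tail2}
\end{align}
\end{lemma}

\begin{proof}
For $k>0$ the field $q(f,k)$ has bounded support, so (\ref{sub}) may be tested with $1-\zeta_r$ for large $r$. Letting $k\to0$, we get $F_r(f)\ge-\sigma(\{|X|\ge r\})$. The measure $\sigma-\div\Phi(f)$ is nonnegative, and its integral against $\zeta_{r'}-\zeta_r$ equals
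$$\int(\zeta_{r'}-\zeta_r)d\sigma+F_r(f)-F_{r'}(f).$$
This stays bounded as $r'\to\infty$. Hence $\div\Phi(f)$ is a finite measure near infinity, and (i) follows.

Since $\Phi(f\wedge k)=\Phi(f)+\Phi(k)-\Phi(f\vee k)$, we may enlarge $\sigma$ so that (\ref{sup}) also holds near infinity. Clearly $f\vee g\in\cQ$. The identity
$$\Phi(f\vee g)+\Phi(f\wedge g)=\Phi(f)+\Phi(g)$$
shows that $\div\Phi(f\wedge g)$ is a finite measure near infinity. Together with (\ref{sup}) for $f\wedge g$, this gives (\ref{sub}) for $f\wedge g$. The same identity gives the equality in (ii).

In (iii) we have $F(f_j)\le F_r(f_j)\to F_r(f)$ for every large $r$, and it remains to let $r\to\infty$.

For (\ref{tail1}) write $\psi=(1-\zeta_r)\psi+\zeta_r\psi$. For (\ref{tail2}) write $\psi=\zeta_r+(1-\zeta_r)\psi-\zeta_r(1-\psi)$. In both cases the term $(1-\zeta_r)\psi$ contributes at most $\sigma(\{|X|\ge r\})\|\psi\|_\infty$. The last term contributes at most $C_r\max_{[0,k]}|\Phi|\,(1+\|\psi\|_{W^{1,\infty}})$. We conclude by letting $r\to\infty$ sufficiently slowly as $k\to0$.
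\end{proof}

We write $f\lesssim g$ if $E_l(f)\subset E_l(g)$, up to null sets, for all sufficiently small $l>0$. If $f,g\in\cQ$ and $f\lesssim g\lesssim f$, then $f=g$ outside a bounded set, so $F(f)=F(g)$.

\subsection{Minkowski sums and an obstacle problem}

For $s>0$ let $(s\cdot f)(X)=f(X/s)$. If $g$ has open level sets, let
$$(f\oplus g)(X)=\esssup_{X'}\min(f(X'),g(X-X')).$$
Then $E_l(s\cdot f)=sE_l(f)$ and $E_l(f\oplus g)=E_l(f)+E_l(g)$. Here, and whenever we form sums or convex hulls, a measurable set is replaced by the set of its density points. A bounded open set $D$ is identified with the function $M\one_D$. Thus $f\oplus D$ is a.e. a countable supremum of translates of $f$.

Let $D$ be bounded, open and convex. For any $E$, the set $E+D$ has null boundary, and its perimeter is locally bounded independently of $E$. Indeed, if $E$ is cut by a fine cubic grid, the sum of each piece with $D$ is star-shaped with respect to a ball of fixed radius. In particular, the functions $f\oplus D$ form a bounded family in $BV_{loc}$.

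We denote by $f^*$ the essential upper semicontinuous envelope of $f$. If the level sets of $f$ have null boundaries, then $f^*=f$ a.e.

A \emph{core} is a bounded open set $C\ni0$ with null boundary. Let $\cS(C)$ be the class of decaying functions that equal $M$ on $C$ and are subsolutions outside $\overline C$. Let $\cS\subset\cQ$ be the union of these classes. It is closed under $\vee$, under dilations, and under $f\mapsto f\oplus D$ for a convex core $D$.

Let $\Phi_N$ be the piecewise affine interpolation of $\Phi$ with nodes $jM/N$.

\begin{lemma}\label{lemApp}
Let $G$ be a decaying upper semicontinuous function equal to $M$ on a core $C$, and put $G_r(X)=\max_{|X'-X|\le r}G(X')$. There are numbers $\rho_N\to0$ and functions $z_N$ such that

(i) $z_N=M$ on $C_N=C+\B_{3\rho_N}$, $z_N$ is a subsolution for the flux $\Phi_N$ outside $\overline{C_N}$, and $z_N\le\rho_N+G_{4\rho_N}$;

(ii) $(f-z_N)^+\to0$ in $L^1_{loc}$ for every $f\in\cS(C)$ with $f\le G$.

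Moreover, $\cS(C)$ contains a largest function $z\le G$. If $f\le G$ satisfies (\ref{sub}) outside a compact subset of $\B_R$, and $r\ge R$, then
\begin{equation}\label{obst}
-\int q(f,z)\cdot\nabla\psi\,dX\le\int\psi\,d\sigma\quad\mbox{for }\psi=1-\zeta_r\mbox{ and for }\psi=\zeta_r-\zeta_R.
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $\rho>0$ and a Lipschitz constant $L\ge1$ of $\Phi_N$. We construct a function $y$ on a time grid with step $\rho/(2L)$, starting from $y=\rho$ at a time preceding the support of $G_{4\rho}$. At each grid time we replace $y$ by $y\wedge(\rho+G_{3\rho})$, and then by $M$ on the section of $C+\B_{3\rho}$. Between grid times, $y$ is the Kruzhkov solution of $\div\Phi_N(y)=0$.

Finite speed of propagation and the maximum principle give $\rho\le y\le\rho+G_{4\rho}$, and $y=M$ on $C+\B_{2\rho}$. Outside the closure of $C+\B_{3\rho}$ all jumps in time are downward, so $y$ is a subsolution there. In the ball $X+\B_\rho$ no downward jump goes below $G(X)$. Hence $\div\Phi_N(y\wedge k)\ge0$ in this ball for $k\le G(X)$.

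Let $f\le G$ satisfy (\ref{sub}) in an open set containing the support of a bounded Lipschitz function $\psi\ge0$. Take $k=y(X')$ in the inequality for $f(X)$, and $k=f(X)$ in the inequality for $y(X')$. Testing with $\psi(X)\chi_\rho(X-X')$ and adding, we obtain
\begin{multline}\label{kuz}
-\iint q(f(X),y(X'))\cdot\nabla\psi(X)\,\chi_\rho(X-X')\,dXdX'\\
\le\int\psi\,d\sigma+C_\rho\|\Phi-\Phi_N\|_\infty\|\psi\|_\infty.
\end{multline}
Here $q(f(X),y(X'))$ vanishes unless $X$ lies in the bounded set $E_\rho(G)$. Therefore $\psi$ need not have compact support, and $C_\rho$ depends only on $\rho$ and $G$. Choose $\rho=\rho_N\to0$ so slowly that $C_{\rho_N}\|\Phi-\Phi_N\|_\infty\to0$, and put $z_N=y\vee C_N$. Then (i) holds.

For (ii), let $G$ vanish for $|t|\ge T$, and take $\psi=(T-t)\psi_0(X)$ for $|t|<T$. Here $0\le\psi_0\le1$, $\psi_0=0$ near $\overline C$, and $\psi_0=1$ outside $C+\B_\rho$. The integrand in (\ref{kuz}) vanishes for $X\in C+\B_\rho$. So the left-hand side equals $\iint(f(X)-y(X'))^+\chi_\rho(X-X')\,dXdX'$, and (ii) follows from the continuity of translations of $f$ in $L^1_{loc}$.

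By $BV$ compactness, along a subsequence $z_N\oplus\B_{1/j}\to z^j$ in $L^1_{loc}$ for every $j$. The functions $z^j$ decrease in $j$. They satisfy $z^j\le G_{2/j}$ and are subsolutions for $\Phi$ outside the closure of $C+\B_{2/j}$. Hence their limit $z$ belongs to $\cS(C)$ and $z\le G$. By (ii), $z$ is the largest such function, and $z_N\to z$ in $L^1_{loc}$ along the subsequence. Now (\ref{kuz}) yields (\ref{obst}).
\end{proof}

\begin{corollary}\label{corEnv}
Let $Z\in\cQ$, and suppose that all level sets of $Z$ are cores. Let $Z^{[k]}$ be the largest function in $\cS(E_k(Z))$ that does not exceed $Z\vee E_k(Z)$. Then $F(Z^{[k]})\to F(Z)$ as $k\to0$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lemApp} with $G=(Z\vee E_k(Z))^*$ and $f=Z$. The field $q(Z,Z^{[k]})$ vanishes on $E_k(Z)$ and equals $\Phi(Z)-\Phi(Z^{[k]})$ elsewhere. As $r\to\infty$, the two inequalities (\ref{obst}) give
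$$0\le F(Z)-F(Z^{[k]})\le\sigma(\{|X|\ge R\})+2\max_{[0,k]}|\Phi|\,\|\nabla\zeta_R\|_1.$$
Let $k\to0$ and then $R\to\infty$.
\end{proof}

\section{Monotonicity of the flux at infinity}\label{secF}

This section is devoted to the following statement.

\begin{theorem}\label{thF}
Let $u,v\in\cS(\B_R)$, $v\le u$, and $u\le M/2$ outside $\B_R$. Suppose that

(A) $u=u^*$ a.e.;

(B) $v$ is the limit of an increasing sequence of functions $v_j\in\cS(\B_R)$ with bounded supports.

Then $F(v)\le F(u)$.
\end{theorem}

Put $K_l=\Int\conv E_l(u)$. Let $V\ge u$ be the function with level sets $K_l$, and let $V_k$ be the function with level sets $K_{l\vee k}$. We call $k\in(0,M/2)$ \emph{regular} if $l\mapsto\meas K_l$ is continuous at $k$. All but countably many $k$ are regular. By $h_K$ we denote the support function of a convex set $K$.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lemPol}
Let a flux $\Psi$ be affine between consecutive nodes $l_0<\cdots<l_m=M$. Let $K^1\supset\cdots\supset K^m$ be compact convex sets with nonempty interior such that, for $1\le j<m$ and $\nu\in\R^d$,
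\begin{equation}\label{comp}
h_{K^j}(\nu)>h_{K^{j+1}}(\nu)\quad\Longrightarrow\quad\Psi(l_j)\cdot\nu=\max_{l_0\le l\le l_j}\Psi(l)\cdot\nu.
\end{equation}
Let $z\ge l_0$ equal $M$ on a core $C$ and be a subsolution for $\Psi$ outside $\overline C$. Define $W\ge l_0$ by
$$E_l(W)=E_l(z)+\Int K^j,\qquad l_{j-1}\le l<l_j.$$
Then $W$ is a subsolution for $\Psi$ outside $\overline C+K^m$.
\end{lemma}

\begin{proof}
The function $U_j=z\oplus\Int K^j$ belongs to $BV_{loc}$ and is a subsolution outside $\overline C+K^j$. At every point of $\overline C+K^j$ the set $\{U_j=M\}$ has positive lower density. The truncations of $W$ and $U_j$ to $[l_{j-1},l_j]$ coincide, and $U_j\wedge l_j\le W$. In particular, $W\in BV_{loc}$.

We use the chain rule in $BV$ \cite[Theorem 3.99]{AFP}. The diffuse part of $\div\Psi(W\vee k)$ is the sum over $j$ of the restrictions of $\div\Psi(U_j)$ to the sets where $U_j$ has an approximate limit in $(l_{j-1}\vee k,l_j)$. Such a set does not meet $\overline C+K^j$, so the diffuse part is nonpositive.

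Now let $X\notin\overline C+K^m$ be a jump point of $W$, with traces $W^+>W^-$ and normal $\nu$ pointing to the side of $W^-$. We may assume that all $U_j$ have one-sided traces at $X$ with respect to $\nu$, since this holds $\mathcal H^{d-1}$-a.e. We must prove that
\begin{equation}\label{jump}
\Psi(W^+)\cdot\nu\ge\Psi(l)\cdot\nu\qquad\mbox{for }W^-\le l\le W^+.
\end{equation}
Choose $j$ with $l_{j-1}<W^+\le l_j$. The corresponding traces of $U_j$ satisfy $U_j^+\wedge l_j=W^+$ and $U_j^-\le W^-$.

Suppose first that $U_j^+=W^+$. Then $X\notin\overline C+K^j$: for $j=m$ this is assumed, and for $j<m$ both traces of $U_j$ are less than $M$. So (\ref{jump}) follows from the subsolution property of $U_j$.

Otherwise $j<m$ and $W^+=l_j<U_j^+$. Fix $l$ with $l_j<l<U_j^+\wedge l_{j+1}$. Since $X\in\overline{E_l(U_j)}$, we can write $X=X'+P$ with $X'\in\overline{E_l(z)}$ and $P\in K^j$. We have $U_j>l>U_j^-$ on the convex set $X'+\Int K^j$. Hence this set lies on the side of $W^+$, that is, $P\cdot\nu=h_{K^j}(\nu)$.

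Furthermore, $P\notin K^{j+1}$. Otherwise $E_l(W)$ would have positive density at $X$, although $l>W^+$. Choose $\xi$ with $P\cdot\xi>h_{K^{j+1}}(\xi)$. For every $\eps>0$,
$$h_{K^j}(\nu+\eps\xi)\ge P\cdot(\nu+\eps\xi)>h_{K^{j+1}}(\nu)+\eps h_{K^{j+1}}(\xi)\ge h_{K^{j+1}}(\nu+\eps\xi).$$
Applying (\ref{comp}) to $\nu+\eps\xi$ and letting $\eps\to0$, we obtain (\ref{jump}).
\end{proof}

\begin{lemma}\label{lemMink}
Let $f\in\cS(C)$, $s>0$, and let $k$ be regular. Then $f\oplus s\cdot V_k$ and $f\oplus s\cdot V$ belong to $\cS(C+\B_{sR})$. Also $V_k,V\in\cS(\B_R)$.
\end{lemma}

\begin{proof}
Let $f_N$ and $u_N$ be given by Lemma~\ref{lemApp} for $G=f^*$ and $G=u^*$. Let $l_0<\cdots<l_m=M$ be the nodes of $\Phi_N$ exceeding the number $\rho_N$ attached to $u_N$. Then $l_0\to0$ and $E_{l_0}(u_N)$ is bounded. Put
$$K^j=\overline{\conv}\,E_{l_{j-1}}(u_N)\ \mbox{ if }l_j>k,\qquad K^j=K^{j+1}\ \mbox{ if }l_j\le k.$$

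We verify (\ref{comp}) for $\Psi=\Phi_N$. Only nodes $l_j>k$ need to be considered. Suppose that the conclusion of (\ref{comp}) fails. Then the largest maximum point $c$ of $\Phi_N\cdot\nu$ on $[l_0,l_j]$ is a node and $c\le l_{j-1}$. In the half-space $\Omega=\{X\cdot\nu>h_{K^{j+1}}(\nu)\}$ the function $u_N$ is a subsolution and $u_N\le l_j$. The test function $(X\cdot\nu-h_{K^{j+1}}(\nu))^+$ gives
$$\int_{\Omega\cap\{u_N>c\}}(\Phi_N(u_N)-\Phi_N(c))\cdot\nu\,dX\ge0.$$
The integrand is negative, so $u_N\le c\le l_{j-1}$ a.e. in $\Omega$. Hence $h_{K^j}(\nu)=h_{K^{j+1}}(\nu)$, which proves (\ref{comp}).

Apply Lemma~\ref{lemPol} to $f_N\vee l_0$ and the sets $sK^j$. We get functions $W_N$ that are subsolutions for $\Phi_N$ outside compact sets shrinking to $\overline{C+\B_{sR}}$. We claim that $W_N\to W=f\oplus s\cdot V_k$ a.e.

Let $l<l'$. By Lemma~\ref{lemApp}(ii), for large $N$ the set $\conv E_l(u_N)$ contains any given compact subset of $K_{l'}$. Likewise, $E_l(f_N)$ eventually meets any given subset of $E_{l'}(f)$ of positive measure in a set of positive measure. Therefore $\liminf W_N\ge W$. The upper bound in Lemma~\ref{lemApp}(i) and the regularity of $k$ give $\limsup W_N\le W^*$. Since $W^*=W$ a.e., the claim follows, and $W\in\cS(C+\B_{sR})$.

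Letting $k\to0$, we obtain the assertion for $f\oplus s\cdot V$. For the last assertion take $f=\B_\eps$ and $s=1$, and let $\eps\to0$.
\end{proof}

By John's theorem (see \cite{Sch}) there are points $c_k$ and invertible matrices $L_k$ with
$$c_k+L_k\B_1\subset K_k\subset c_k+L_k\B_d.$$
Since $\B_R\subset K_k$, we have $\|L_k^{-1}\|\le d/R$. Under a substitution $X=c+L_kX'$, integrals of the form $\int\Phi(\cdot)\cdot\nabla\psi\,dX$ keep their form if $\Phi$ is replaced by
$$\Phi^k=|\det L_k|\,L_k^{-1}\Phi.$$

\begin{lemma}\label{lemK}
There are constants $C_0,C_1$ such that the following holds.

(i) $|\Phi^k(l)|\le C_0$ for regular $k$ and $0\le l\le k$.

(ii) If $f\in\cQ$ and $f\lesssim s\cdot V\oplus K_{k_0}$ for some $k_0>0$ and $s\in(0,1]$, then $F(f)\le C_1s$.

(iii) Let $\delta>0$. If $k_0$ is small enough, then for each $k>0$ we have $K_k\subset K_{k_0}+\delta(K_l-K_l)$ for all sufficiently small $l$.
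\end{lemma}

\begin{proof}
(i) For $l\le k$ we have $q(V_k,l)=\one_{K_k}(\Phi(V)-\Phi(l))$. By Lemma~\ref{lemMink}, the distribution $m_l=-\div q(V_k,l)$ is nonnegative outside $\overline{\B_R}$. Its value on $1-\zeta_{2R}$ is bounded independently of $k$ and $l$. Moreover, $m_l-m_0=\Phi(l)\cdot D\one_{K_k}$, and convex sets have uniformly bounded perimeter in $\B_{4R}$. Hence the total variation of $\Phi(l)\cdot D\one_{K_k}$ is uniformly bounded. It equals the total variation of $\Phi^k(l)\cdot D\one_{L_k^{-1}K_k}$, and $L_k^{-1}K_k$ contains a unit ball. This proves (i).

(ii) Let $k\le k_0$ be small and regular. For a convex body $D$ put
$$P(D)=\int_{\partial D}\max_{0\le l\le k}\Phi(l)\cdot\nu\,d\mathcal H^{d-1}.$$
This is $d$ times the mixed volume of $d-1$ copies of $D$ and $\conv\Phi([0,k])$. By (i), $P(K_k)$ is bounded, while $P(K_{k_0})\to0$ as $k\to0$. Multilinearity and monotonicity of mixed volumes \cite[Section 5.1]{Sch} give, for $D=sK_k+K_{k_0}$,
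$$P(D)\le P(K_{k_0})+((1+s)^{d-1}-1)P(K_k).$$
Let $p$ be the gauge of $D$ and $\psi=\min(1,(2-p)^+)$. The Lipschitz constant of $\psi$ is at most $1/R$, and $f\le k$ outside $D$. Hence $-\int\Phi(f)\cdot\nabla\psi\,dX\le2^dP(D)$. Now use (\ref{tail2}) and let $k\to0$.

(iii) The set $D=\bigcup_l(K_l-K_l)$ is open, convex and symmetric. It is totally bounded for the seminorm that it defines, and so is its subset $\bigcup_kK_k$. Hence $\bigcup_kK_k\subset K_{k_0}+\frac\delta2D$ for small $k_0$. The compact set $\overline{K_k}$ is then covered by the open sets $K_{k_0}+\delta(K_l-K_l)$, which increase as $l\downarrow0$.
\end{proof}

\subsection{Star-shaped functions}

For parameters $\theta\in(0,1/2)$ and $k_0\in(0,M/2)$ put
$$Q=K_{k_0},\qquad\Theta=(1-\theta)Q\oplus\theta\cdot V\in\cS,\qquad\Theta_l=E_l(\Theta)=(1-\theta)Q+\theta K_l.$$
For $l\le k_0$ we have $Q\subset\Theta_l\subset K_l$. For $l\le k$ we have
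$$\Theta_l-\theta c_k\supset\theta(K_l-c_k)\supset\theta L_k\B_1.$$
Also $c_k\in L_k\B_d$, because $0\in K_k$. Consequently, for $l\le k$,
\begin{equation}\label{incl}
K_l,\quad K_l-\theta c_k,\quad K_k-K_k\quad\mbox{are contained in}\quad\frac{2d}\theta(\Theta_l-\theta c_k).
\end{equation}
We call $f$ \emph{star-shaped} if its level sets are open and nonempty and, for all sufficiently small $l$,
$$(1-s)E_l(f)+s\Theta_l\subset E_l(f)\qquad\forall s\in[0,1].$$

The next lemma says that $F$ is uniformly continuous at star-shaped functions. The reason is that, after a blow-up, the flux through a level surface is given by Godunov's formula, which involves only the positions of the level sets.

\begin{lemma}\label{lemCont}
There is a function $\omega_\theta$, independent of $k_0$, with $\omega_\theta(\gamma)\to0$ as $\gamma\to0$ and with the following property. Let $f,g\in\cQ$, $g\lesssim f\lesssim2\cdot V$, and let $f$ be star-shaped. Suppose that for arbitrarily small regular $k$
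\begin{equation}\label{close}
(1-\gamma)E_l(f)+\gamma\theta c_k\subset E_l(g)\quad\mbox{up to null sets,}\qquad0<l\le k.
\end{equation}
Then $|F(f)-F(g)|\le\omega_\theta(\gamma)$.
\end{lemma}

\begin{proof}
Assume the contrary. Then there are $\gamma_j\to0$ and pairs $f_j,g_j$, each with its own $k_0$, for which $|F(f_j)-F(g_j)|$ stays away from zero. Choose regular $k_j$ so small that all the assumed inclusions hold for $l\le k_j$ and $\eps_{k_j}(f_j)+\eps_{k_j}(g_j)\le1/j$.

Pass to the variables $L_{k_j}^{-1}(X-\theta c_{k_j})$ and the flux $\Psi_j=\Phi^{k_j}$. By Lemma~\ref{lemK}(i), $|\Psi_j|\le C_0$ on $[0,k_j]$. Since $\|L_{k_j}^{-1}\|$ is bounded, the errors in (\ref{tail1}), (\ref{tail2}) tend to zero for each fixed test function of the new variables. For $0\le l\le k_j$ the set $E_l(f_j)$ is now star-shaped with respect to $\B_\theta$, so its gauge is Lipschitz with constant $1/\theta$. Moreover,
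$$(1-\gamma_j)E_l(f_j)\subset E_l(g_j)\subset E_l(f_j),\qquad E_{k_j}(f_j)\subset\B_{4d}.$$

For rational $e\in\R^d$ and $\beta\in\R$, let $l_j=l_j(e,\beta)$ be the largest $l\in[0,k_j]$ with $\Psi_j(l)\cdot e\ge\beta$, if there is one. After passing to a diagonal subsequence, we may assume that the gauges of $E_{k_j}(f_j)$ converge locally uniformly to a function $p$, and that for each $(e,\beta)$ one of two cases occurs.
\begin{itemize}
\item The level $l_j$ exists for all large $j$, the vectors $\Psi_j(l_j)$ converge to some $P_{e,\beta}$, and the gauges of $E_{l_j}(f_j)$ converge to some $p_{e,\beta}\le p$.
\item The level $l_j$ exists for no large $j$. In this case we put $p_{e,\beta}=0$.
\end{itemize}

Let $w_j$ stand for either $f_j$ or $g_j$. We may assume that $\Psi_j(w_j\wedge k_j)\rightharpoonup\xi$ weakly-$*$ in $L^\infty$. For both choices, the indicators of $E_{k_j}(w_j)$ and $E_{l_j}(w_j)$ converge a.e. to those of $\{p<1\}$ and $\{p_{e,\beta}<1\}$. The definition of $l_j$ gives
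\begin{equation}\label{b1}
\xi\cdot e\le\beta\quad\mbox{a.e. on }\{p_{e,\beta}<1<p\}.
\end{equation}
In the first case, (\ref{tail1}) gives
\begin{equation}\label{b2}
\int_{\{p_{e,\beta}>1\}}(\xi-P_{e,\beta})\cdot\nabla\psi\,dX\le0
\end{equation}
for compactly supported Lipschitz $\psi\ge0$. Finally, (\ref{tail2}) with $\psi_r=\min(1,(1+r-p)^+/r)$ gives, for every $r>0$,
\begin{equation}\label{b3}
\lim_jF(w_j)=\frac1r\int_{\{1<p<1+r\}}\xi\cdot\nabla p\,dX.
\end{equation}

Use polar coordinates $X=sy$, $y\in\Sigma=\{p=1\}$, in which $dX=s^{d-1}ds\,d\mu(y)$. The bounded field $\nu(y)=\nabla p(sy)$ does not depend on $s$. Let $\tau\in L^\infty(\Sigma,\mu)$ be a weak-$*$ limit point, as $r\to0$, of
$$\frac1r\int_1^{1+r}\xi(sy)\cdot\nu(y)\,ds.$$
By (\ref{b3}), $\lim F(w_j)=\int_\Sigma\tau\,d\mu$. By (\ref{b1}),
$$\tau\le\beta+C_0|\nu-e|\quad\mbox{a.e. on }\Sigma\cap\{p_{e,\beta}<1\}.$$
Now take $\psi=\psi_0\psi_r$ in (\ref{b2}), with smooth $\psi_0\ge0$, and let $r\to0$. The term containing $\nabla\psi_0$ is $O(r)$, so
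$$\int_{\Sigma\cap\{p_{e,\beta}=1\}}\psi_0\,(\tau-P_{e,\beta}\cdot\nu)\,d\mu\ge0.$$
Since $P_{e,\beta}\cdot e\ge\beta$, it follows that
$$\tau\ge\beta-C_0|\nu-e|\quad\mbox{a.e. on }\Sigma\cap\{p_{e,\beta}=1\}.$$

The two subsets of $\Sigma$ in these bounds are complementary, and they are the same for $w_j=f_j$ and $w_j=g_j$. Hence the two functions $\tau$ agree a.e. Indeed, at a typical point where they differed, we could take $\beta$ strictly between their values and $e$ close to $\nu$, and violate one of the bounds. Thus $\lim F(f_j)=\lim F(g_j)$, a contradiction.
\end{proof}

If $g$ is also star-shaped, then by the convexity of $\Theta_l$ condition (\ref{close}) follows from
\begin{equation}\label{close2}
E_l(f)\subset E_l(g)+\gamma(\Theta_l-\theta c_k),\qquad0<l\le k.
\end{equation}

\begin{proposition}\label{proStar}
Fix $\theta$ and $\eps>0$. If $k_0$ is small enough, then $F(w)\le F(z)+\eps$ for all star-shaped $w,z\in\cS$ with $w\lesssim z\lesssim V$.
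\end{proposition}

\begin{proof}
Let $1/\eta$ be a large integer, let $\delta>0$ be small, and let $k_0$ be as in Lemma~\ref{lemK}(iii). For $s=0,\eta,2\eta,\ldots,1$ put
$$z_s=s\cdot z\oplus(1-s)\cdot\Theta,\qquad f_s=(z_s\oplus\eta\cdot V)\vee w,$$
where $z_0=\Theta$ and $z_1=z$. These functions are star-shaped, and they belong to $\cS$ by Lemma~\ref{lemMink}. Also $z_{s-\eta}\lesssim z_s$ and $f_s\lesssim2\cdot V$. Since $\Theta\lesssim w\lesssim z$,
$$w\lesssim f_0\lesssim w\oplus\eta\cdot V,\qquad z\lesssim f_1\lesssim z\oplus\eta\cdot V.$$
By (\ref{incl}), (\ref{close2}) and Lemma~\ref{lemCont},
\begin{equation}\label{ends}
|F(f_0)-F(w)|+|F(f_1)-F(z)|\le2\omega_\theta(2d\eta/\theta).
\end{equation}

Fix $s\ge\eta$. For regular $k$ consider the star-shaped function
$$f_s^k=(z_s\oplus\eta\cdot V_k)\vee f_{s-\eta}\in\cS.$$
Its core does not depend on $k$. As $k\to0$, it increases to a function that has the same level sets as $f_s$ for small $l$. By Lemma~\ref{lemF}(iii),
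$$\limsup_{k\to0}F(f_s^k)\le F(f_s).$$

Now fix $k$. For all sufficiently small $k'$ and $l\le k'$ we have $E_l(z)\subset K_l$ and $K_k\subset\Theta_l+\delta(K_{k'}-K_{k'})$. Therefore
\begin{align*}
E_l(z_s)+\eta K_k&\subset(s-\eta)E_l(z)+\eta K_l+(1-s)\Theta_l+\eta\Theta_l+\delta(K_{k'}-K_{k'})\\
&\subset E_l(f_{s-\eta})+\delta(K_{k'}-K_{k'}).
\end{align*}
By (\ref{incl}) and (\ref{close2}), Lemma~\ref{lemCont} applies to $f_s^k$ and $f_{s-\eta}$ with $\gamma=2d\delta/\theta$. Hence
$$F(f_{s-\eta})\le F(f_s)+\omega_\theta(2d\delta/\theta).$$
Summing over $s$ and using (\ref{ends}), we obtain
$$F(w)\le F(z)+2\omega_\theta(2d\eta/\theta)+\eta^{-1}\omega_\theta(2d\delta/\theta).$$
It remains to choose first $\eta$ and then $\delta$.
\end{proof}

We next extend this result to functions of $\cQ$ that are only approximately star-shaped. For $\lambda\in(0,1)$ put
$$Hf=\lambda\cdot f\oplus(1-\lambda)\cdot\Theta.$$
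Since the sets $\Theta_l$ are convex, $H^jf=\lambda^j\cdot f\oplus(1-\lambda^j)\cdot\Theta$.

\begin{proposition}\label{proApp}
Fix $\theta$ and $\eps>0$, and let $k_0$ and $1-\lambda$ be small enough. Let $W,Z\in\cQ$ be functions whose level sets are cores, and suppose that
$$W\lesssim Z\lesssim V,\qquad HW\lesssim W,\qquad HZ\lesssim Z.$$
Then $F(W)\le F(Z)+\eps$.
\end{proposition}

\begin{proof}
Take a small $k_1$, and put $C=E_{k_1}(Z)$, $z=Z^{[k_1]}$, $w=W^{[k_1]}$. By Corollary~\ref{corEnv}, $F(z)$ and $F(w)$ are as close to $F(Z)$ and $F(W)$ as we wish.

For small $k_1$ we have, up to null sets,
$$\lambda C+(1-\lambda)\Theta_{k_1}\subset C,\qquad H(Z\vee C)\le Z\vee C.$$
By Lemma~\ref{lemMink}, $Hz\vee C$ belongs to $\cS(C)$, and it does not exceed $Z\vee C$. The same is true of $w\vee C$. The maximality of $z$ gives $Hz\le z$ and $w\le z$. In the same way, $Hw\le w$.

Consider the function
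$$\bar z=\sup_{0<s<1}\bigl((1-s)\cdot z\oplus s\cdot\Theta\bigr),$$
where it suffices to take rational $s$. It is star-shaped and belongs to $\cS$, its core being the union of the cores. Moreover, $z\le\bar z\lesssim V$.

We claim that (\ref{close}) holds for $f=\bar z$, $g=z$ and $\gamma=2d(1-\lambda)/\theta$. Let $l\le k$ be small, and move the origin to $\theta c_k$. Take $X=(1-s)X'+sX''$ with $X'\in E_l(z)$ and $X''\in\Theta_l$. Choose $j\ge1$ with
$$\lambda^j\le(1-\gamma)(1-s)<\lambda^{j-1},$$
and put $h=(1-\gamma)(1-s)-\lambda^j\in[0,1-\lambda]$. By (\ref{incl}), $hX'\in\gamma\Theta_l$. Thus
$$(1-\gamma)X\in\lambda^jE_l(z)+(\gamma+(1-\gamma)s)\Theta_l\subset\lambda^jE_l(z)+(1-\lambda^j)\Theta_l.$$
Since $H^jz\le z$, the claim follows.

By Lemma~\ref{lemCont}, $|F(\bar z)-F(z)|\le\omega_\theta(\gamma)$. The same estimate holds for the analogous function $\bar w\le\bar z$. We conclude by applying Proposition~\ref{proStar} to $\bar w$ and $\bar z$.
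\end{proof}

\subsection{Proof of Theorem~\ref{thF}}

For $0<s<1$ put
$$u^s=(1-s)\cdot u\oplus s\cdot V,\qquad v^s=(1-s)\cdot v\oplus s\cdot V.$$
These functions belong to $\cS(\B_R)$ and increase with $s$. They satisfy $u\le u^s\le V$ and $v\le v^s\le u^s$.

Fix $\eps>0$. By (A), $u^s\to u$ a.e. as $s\to0$. By Lemma~\ref{lemF}(iii) there is $\alpha\in(0,1)$ such that
\begin{equation}\label{us}
F(u^s)\le F(u)+\eps,\qquad0<s\le\alpha.
\end{equation}
Let $k_j\downarrow0$ be regular. By (B), $v^s$ is the limit of the functions
$$((1-s)\cdot v_j\oplus s\cdot V_{k_j})\vee v\in\cS(\B_R).$$
Each of them equals $v$ outside a bounded set. Hence, again by Lemma~\ref{lemF}(iii),
\begin{equation}\label{vs}
F(v^s)\ge F(v).
\end{equation}

Fix $\theta$ with $2C_1\theta\le\eps$. For $\lambda$ close to $1$, let $m$ be the largest integer with $\lambda^m\ge1-\alpha$, and let $J$ be the least integer with $\lambda^{J-m}\le\theta$. The ratio $J/m$ stays bounded as $\lambda\to1$. We may therefore fix $\lambda$ and $k_0$ so that Proposition~\ref{proApp} holds with an error at most $\eps m/J$.

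Put $U_0=V$, and $U_i=u^s$ with $s=1-\lambda^{m+1-i}$ for $1\le i\le m$. Put $Y_j=H^jV$ for $j\ge1$, and $Y_j=V$ for $j\le0$. Since $\Theta\lesssim V$,
\begin{equation}\label{chain}
U_i\le U_{i-1},\qquad HU_i\lesssim U_{i-1},\qquad HY_j\lesssim Y_{j+1}\lesssim Y_j.
\end{equation}
For $r=1,\ldots,J$ define
$$Z_r=T_0\vee\cdots\vee T_m,\qquad T_i=U_i\wedge Y_{r-i}.$$
By Lemma~\ref{lemF}(ii), $Z_r\in\cQ$, and its level sets are cores. By (\ref{chain}), $HT_i\lesssim T_{i-1}$ for $i\ge1$, and $HT_0\lesssim T_0$. Hence $HZ_r\lesssim Z_r\lesssim V$.

Define $U_i'$ and $Z_r'$ in the same way, with $v^s$ in place of $u^s$. Then $Z_r'\le Z_r$ and $HZ_r'\lesssim Z_r'$. Proposition~\ref{proApp} gives
\begin{equation}\label{ZZ}
\sum_{r=1}^JF(Z_r')\le\sum_{r=1}^JF(Z_r)+m\eps.
\end{equation}

For small $l$, the function $(T_0\vee\cdots\vee T_{i-1})\wedge T_i$ has the same level sets as $U_i\wedge Y_{r-i+1}$. Repeated use of Lemma~\ref{lemF}(ii) yields
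$$F(Z_r)=F(Y_r)+\sum_{i=1}^m\bigl[F(U_i\wedge Y_{r-i})-F(U_i\wedge Y_{r-i+1})\bigr].$$
The sum over $r$ telescopes, and since $Y_{1-i}=V\ge U_i$,
$$\sum_{r=1}^JF(Z_r)=\sum_{r=1}^JF(Y_r)+\sum_{i=1}^m\bigl[F(U_i)-F(U_i\wedge Y_{J+1-i})\bigr].$$
The same identity holds for $Z_r'$ and $U_i'$.

By the choice of $J$, $Y_{J+1-i}\lesssim2\theta\cdot V\oplus Q$. So the subtracted terms lie in $[0,\eps]$, by Lemmas~\ref{lemF}(i) and \ref{lemK}(ii). Inserting both identities in (\ref{ZZ}) and using (\ref{us}), (\ref{vs}), we find
$$m(F(v)-\eps)\le m(F(u)+\eps)+m\eps.$$
Since $\eps$ is arbitrary, the theorem is proved.

\section{Main results}

\subsection{Proof of Theorem~\ref{th1}}

Replacing $u$ by $u-c$, we may assume that $c=0$. By (P1), both maps $u_0\mapsto u_\pm(t,\cdot)$ are $L^1$-contractions. So it suffices to consider continuous $u_0$ with compact support. We fix $T>0$ and put $M=2\|u_0\|_\infty+2$. By (P2), every e.s. is integrable on $(0,T)\times\R^n$.

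\medskip
\emph{Step 1: the case when $a=0$ on an interval $(-\kappa,\kappa)$.}

We first show that solutions decay uniformly. Let $u_0$ vanish for $|x|\ge R_0$, and let $c'\in[-1,0]$. Let $U$ be the largest e.s. with data equal to $M$ for $x_1<R_0$ and to $c'$ for $x_1>R_0$. By (P1) and translation invariance, $U$ depends only on $(t,x_1)$ and is nonincreasing in $x_1$. By (P2), $c'\le U\le M$.

Test the equation with a cutoff in $x_1$ that equals $1$ on $[R_0+1,R_0+1+L]$ and is supported in $[R_0,R_0+2+L]$. For $t<T$ this gives
$$U\le c'+C/L\qquad\mbox{when }x_1>R_0+1+L,$$
with $C$ independent of $L$. We use this bound in all coordinate directions, together with (P1) and the symmetry $u\mapsto-u$. It follows that $u_\pm\to0$ as $|x|\to\infty$, uniformly for $t<T$. It also follows that $u_-^\eps\vee0$ has bounded support in $(0,T)\times\R^n$ for $0<\eps\le1$.

For a function $f$ on $\Pi$, let $\hat f$ equal $M$ on $\B_R$, equal $f\vee0$ on the rest of the strip $0<t<T$, and vanish elsewhere. Take $R$ so large that, in the part of the strip outside $\B_R$, we have $|x|>R_0$ and $u_+<\kappa$.

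Let $f$ be one of $u_+$, $u_-$, $u_-^\eps$. Outside $\overline{\B_R}$, the diffusion terms vanish in the entropy inequalities for $(f-k)^+$, $k\ge0$. There $\hat f$ has zero trace at $t=0$ and jumps downward at $t=T$. Hence $\hat f\in\cS(\B_R)$. By (\ref{eps}), the function $\widehat{u_-}$ satisfies condition (B) of Theorem~\ref{thF}.

We check (A) for $\widehat{u_+}$. Given $\eps>0$, for small $\rho$ we have $u_0(x)\le u_0(x+y)+\eps$ whenever $|y|<2\rho$. By (P1), $u_+(t,x)\le u_+^\eps(t,x+y)$ for such $y$. Averaging, we get, for every $x$ and a.e. $(t,x')$ with $|x'-x|<\rho$,
$$u_+(t,x')\le g_\rho(t,x):=\int u_+^\eps(t,y)\chi_\rho(x-y)\,dy.$$
Since $u_+^\eps$ is a weak solution, $g_\rho$ is continuous. Thus $(u_+)^*\le g_\rho$ in $\Pi$. Letting $\rho\to0$ and then $\eps\to0$, we obtain (A).

Put $\mathcal F(f)=F(\hat f)$. Theorem~\ref{thF} gives
$$\mathcal F(u_-)\le\mathcal F(u_+).$$
The functions $-u_-$ and $-u_+$ are the largest and the smallest e.s. for the flux $-\varphi(-u)$, the diffusion $a(-u)$ and the data $-u_0$. Let $\mathcal F'(f)$ be the flux at infinity of $\widehat{-f}$ for this equation. The same argument gives
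$$\mathcal F'(u_+)\le\mathcal F'(u_-).$$

Finally, test equation (\ref{1}) with $\zeta_r$ on the strip $0<t<T$ and let $r\to\infty$. The diffusion term disappears because $A(u_\pm)$ is integrable. For a.e. $T$ we obtain
$$\int u_\pm(T,x)\,dx=\int u_0\,dx-\mathcal F(u_\pm)+\mathcal F'(u_\pm).$$
Therefore $\int(u_+-u_-)(T,x)\,dx\le0$, and $u_+=u_-$.

\medskip
\emph{Step 2: arbitrary diffusion.}

Choose a smooth $g$ with $0\le g\le1$, $g=0$ on $[-\kappa,\kappa]$, and $g=1$ outside $[-2\kappa,2\kappa]$. Let $A^\kappa$ and $B_j^\kappa$ correspond to the matrix $b^\kappa=gb$. By Step 1, the modified equation has a unique e.s. $w^\kappa$ with data $u_0$. Let $u$ be any e.s. of the original problem. We show that $w^\kappa\to u$ in $L^1((0,T)\times\R^n)$ as $\kappa\to0$, which proves uniqueness.

Let $w$ be the largest e.s. of the modified equation with data $u_0+\eps$, $0<\eps<1$. We double the variables, writing $u=u(t,x)$ and $w=w(s,y)$. Let $\eta$ be a smooth convex approximation of $r\mapsto r^+$, and add the two entropy inequalities for $\eta(u-w)$.

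By Definition~\ref{def1}(ii), $\div_xB_j^\kappa(u)=g(u)\div_xB_j(u)$. So the sum of the two dissipation terms is at least
\begin{multline*}
2\eta''(u-w)\sum_j\div_xB_j^\kappa(u)\,\div_yB_j^\kappa(w)\\
=2\sum_{i,i'}\partial_{x_i}\partial_{y_{i'}}\int_{-M}^u\!\int_{-M}^w\eta''(\xi-\xi')\bigl(b^\kappa(\xi)^\top b^\kappa(\xi')\bigr)_{ii'}\,d\xi'd\xi.
\end{multline*}
The equality follows by applying the chain rule first in $y$ and then in $x$. As $\eta(r)\to r^+$, the matrix of double integrals converges boundedly to $A^\kappa(u\wedge w)-A^\kappa(-M)$.

Put $\mathcal A=A^\kappa(u\vee w)-A^\kappa(w)$, so that $A^\kappa(u\wedge w)=A^\kappa(u)-\mathcal A$. Put also $E=A-A^\kappa$. In the limit we obtain
\begin{multline}\label{dbl}
(\partial_t+\partial_s)(u-w)^++(\nabla_x+\nabla_y)\cdot(\varphi(u\vee w)-\varphi(w))\\
-\sum_{i,i'}(\partial_{x_i}+\partial_{y_i})(\partial_{x_{i'}}+\partial_{y_{i'}})\mathcal A_{ii'}\le D_x^2\cdot\bigl(E(u\vee w)-E(0\vee w)\bigr).
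\end{multline}
On the right we have subtracted a function independent of $x$. Since $E'$ is bounded and vanishes outside $[-2\kappa,2\kappa]$,
$$|E(u\vee w)-E(0\vee w)|\le C\min(|u|,2\kappa).$$

Test (\ref{dbl}) with the product of $\chi_\delta(x-y)$, a mollifier in $t-s$, and cutoffs in $t$ and $x$. Let the time mollifier concentrate, and then let the spatial cutoff tend to $1$. If $u(t,x)>w(t,y)$, then $u(t,x)>\eps/2$ or $w(t,y)<\eps/2$. By (P2), both of these sets have finite measure in $(0,T)\times\R^n$. So the terms with derivatives of the spatial cutoff disappear. For a.e. $t<T$ we get
\begin{multline*}
\iint(u(t,x)-w(t,y))^+\chi_\delta(x-y)\,dxdy\\
\le\iint|u_0(x)-u_0(y)|\chi_\delta(x-y)\,dxdy+\frac C{\delta^2}\int_0^T\!\!\int\min(|u|,2\kappa)\,dxdt.
\end{multline*}

By (\ref{eps}), we may let $\eps\to0$ and replace $w$ by $w^\kappa$. Integrate in $t$, let $\kappa\to0$, and then let $\delta\to0$. Since $u$ and $u_0$ are integrable, we find that $(u-w^\kappa)^+\to0$ in $L^1((0,T)\times\R^n)$. The symmetry $u\mapsto-u$ gives the same for $(w^\kappa-u)^+$. This completes the proof.

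\subsection{Proof of Theorem~\ref{th2}}

For data satisfying the assumption the e.s. is unique, by Theorem~\ref{th1} or, in the periodic case, by \cite[Theorem 1.3]{Pa}. If $u_0$ satisfies the assumption, then $u=u_-$ and $(u-v)^+\le(u_--v_-)^+$. If $v_0$ does, then $v=v_+$ and $(u-v)^+\le(u_+-v_+)^+$. In both cases the conclusion follows from (P1).

\subsection{Proof of Theorem~\ref{th3}}

We use power fluxes, as in the examples of Kruzhkov and Panov \cite{KrPa1,KrPa2}. Let first $n=2$, with space variables $x,y$. Choose $0<\alpha<\beta$ such that $\gamma=1-\alpha-\beta\in(0,p-1)$, and put
$$\varphi(u)=-(|u|^\alpha/\alpha,\ |u|^\beta/\beta).$$
In the quadrant $x,y>0$ define
$$U=(y/x)^{1/(\beta-\alpha)},\qquad r=xU^{1-\alpha}=yU^{1-\beta}.$$
The vector $\varphi'(U)$ is radial, so $U$ is a smooth stationary solution.

Let $u_0=U$ on the part of the quadrant where $U<1$ and $r<1$, and let $u_0=0$ elsewhere. The set $\{u_0>l\}$ lies in the rectangle $(0,l^{\alpha-1})\times(0,l^{\beta-1})$, whose area is $l^{-1-\gamma}$. Hence $u_0\in L^p$ and $u_0\to0$ at infinity.

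Direct differentiation gives, for $0\le\tau\le1$,
$$\varphi(\tau U)\cdot\nabla r=Ug(\tau),\qquad g(\tau)=\frac1{\beta-\alpha}\Bigl(\frac{1-\beta}\alpha\tau^\alpha-\frac{1-\alpha}\beta\tau^\beta\Bigr).$$
Put $\lambda=g(1)=\gamma/(\alpha\beta)>0$. The function $\tau^{-\alpha}(g(\tau)-\lambda\tau)$ decreases and vanishes at $\tau=1$. Also $g$ is bounded and is smooth near $1$. Hence, for some $\Lambda>0$,
\begin{equation}\label{g}
\lambda\tau-g(\tau)\le0,\qquad\Lambda\tau+g(\tau)\le\Lambda+g(1),\qquad0\le\tau\le1.
\end{equation}

In the quadrant put
$$\underline u=U\,\one_{\{U<1,\ r<1-\Lambda t\}},\qquad\overline u=(U\wedge1)\,\one_{\{r>\lambda t\}}.$$
Outside the quadrant put $\underline u=0$ and $\overline u=\one_{\{x<0\}}$. At $t=0$ we have $\underline u=u_0\le\overline u$.

We check that $\underline u$ is a subsolution and $\overline u$ is a supersolution in $\Pi$. At a jump let $\nu$ point to the lower side, and let $l$ run between the two states. A subsolution requires that the upper state maximize $\Phi(l)\cdot\nu$. A supersolution requires that the lower state do so. There are four jump surfaces.
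\begin{itemize}
\item For $\underline u$ on $r=1-\Lambda t$ we have $\nu=(\Lambda,\nabla r)$, and the condition is the second inequality in (\ref{g}).
\item For $\underline u$ on $y=x$ we have $\nu=(0,-1,1)$, and $\Phi(l)\cdot\nu=l^\alpha/\alpha-l^\beta/\beta$ increases on $[0,1]$.
\item For $\overline u$ on $r=\lambda t$ we have $\nu=(\lambda,-\nabla r)$, and the condition is the first inequality in (\ref{g}).
\item For $\overline u$ on $x=0$, $y<0$ we have $\nu=(0,1,0)$, and $\Phi(l)\cdot\nu=-l^\alpha/\alpha\le0$.
\end{itemize}
Both functions are continuous across the positive coordinate half-axes. The line $x=y=0$ is removable, since it has codimension two and the fluxes are bounded.

By (P2), $u_+^\eps\ge\eps$, so the set $\{\underline u>u_+^\eps\}$ is bounded. The set $\{u_-^\eps>\overline u\}$ lies in $\{u_-^\eps>0\}$, which has finite measure in every strip $0<t<T$ by (P2) with $k=-\eps/2$. Therefore the inequalities $\div q(\underline u,u_+^\eps)\le0$ and $\div q(u_-^\eps,\overline u)\le0$ may be integrated over the whole space. They give $\underline u\le u_+^\eps$ and $u_-^\eps\le\overline u$. By (\ref{eps}), on the nonempty open set where $U<1$ and $r<\min(\lambda t,1-\Lambda t)$ we have
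$$u_-\le\overline u=0<\underline u\le u_+.$$

For $n>2$ we take the remaining flux components to be zero, and multiply $u_0$ and $\underline u$ by the indicator of the unit cube in the remaining variables. The same argument applies.

\end{document}
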